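# The Anderson transition in large sample autocovariance matrices with heavy tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sample covariance matrix and the symmetrized sample autocovariance matrices of a $p$-dimensional linear time series with independent coordinates, sample size $n$ and tail index $\alpha\in(2,4)$. Their leading eigenvectors are known to be close to coordinate vectors. We show that a typical eigenvector loses this property exactly at the dimension $p_n^*$, which equals $n^{2/\alpha-1/2}$ up to a slowly varying factor. At this dimension the whole bulk of the spectrum undergoes an Anderson transition. The local eigenvalue process converges to a Poisson process if $p/p_n^*\to0$ and to the sine process of the Gaussian orthogonal ensemble if $p/p_n^*\to\infty$. If the ratio has a finite positive limit, it converges to a member of a universal one-parameter family, which we construct. In all three regimes we find the limit law of the eigenvector entries. A typical eigenvector occupies a number of coordinates of order $1+(p/p_n^*)^2$.

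*Keywords:* regular variation, sample autocovariance matrix, eigenvector localization, Poisson statistics, bulk universality, Rosenzweig–Porter model.

## 1. Introduction

### 1.1. Some history

When a time series has infinite fourth moment, its sums of squares fluctuate on a larger scale than its sums of cross products [11]. For independent coordinates and fixed dimension $p$, the sample covariance matrix is therefore nearly diagonal, and all its eigenvectors are close to coordinate vectors.

Part of this picture survives when $p$ grows with the sample size $n$. The largest eigenvalues have Poisson limits [5, 10]. Heiny and Mikosch proved that any fixed number of leading eigenvectors is localized, first for iid entries [14] and then for sample autocovariance matrices of linear processes [15]. They allow general polynomial growth of $p$. Their tool is an approximation in spectral norm on the scale of the largest eigenvalue. It does not resolve the bulk eigenvalues, whose spacings are much smaller.

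In the bulk one expects either localized eigenvectors with Poisson statistics, or extended eigenvectors with the statistics of the Gaussian orthogonal ensemble (GOE). The passage from one to the other is called an *Anderson transition*. Its study for heavy-tailed matrices goes back to Cizeau and Bouchaud [8]. For Wigner matrices, GOE statistics hold in the bulk when $\alpha>2$ [1] and when $1<\alpha<2$ [3]. A localization transition for eigenvectors is established in [2] for ranges of $\alpha<1$. To our knowledge, the local bulk statistics of sample covariance matrices with infinite fourth moment and $p/n\to0$ have not been determined.

The standard toy model for the transition is due to Rosenzweig and Porter [20]. It is a random diagonal matrix plus a small independent GOE matrix. An intermediate phase with fractal eigenvectors was predicted in [16] and established in [6, 24]; see [7, 13] for recent work. Poisson and GOE statistics on the two sides of the critical scale follow from [23] and [18]. The critical two-point function of the unitary version was computed in [17].

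### 1.2. Our model

*Linear dependence.* Let $(Z_{it})$ be an iid field with generic element $Z$, and let
$$X_{it}=\sum_{l=0}^m h_l\,Z_{i,t-l}$$
for real coefficients $h_0,\dots,h_m$. The rows are thus independent moving averages, as in [10].

*Heavy-tail condition.* We assume that $\mathbb EZ^2=1$ and that $Z$ has an even smooth density $f$ such that
$$f\text{ is regularly varying with index }-1-\alpha,\quad \alpha\in(2,4),\qquad |f^{(k)}|\le C_kf,\quad k\ge1. \tag{1.1}$$
The standardized $t$-distribution with $\alpha$ degrees of freedom is an example.

*The matrices.* Put $\mathbf X(s)=(X_{i,t+s})_{i\le p,\,t\le n}$. Fix $0\le s_1\le s_2$ with $\tau=\sum_{s=s_1}^{s_2}\sum_lh_lh_{l+s}\ne0$, and set
$$\mathbf S=\frac1{2\tau}\sum_{s=s_1}^{s_2}\big(\mathbf X(0)\mathbf X(s)'+\mathbf X(s)\mathbf X(0)'\big).$$
Up to scaling and centering, this is the symmetrized matrix of [15, Section 3.4]. The assumption $\tau\neq0$ is the non-degeneracy condition used there. For $s_2=0$ we obtain the sample covariance matrix. We call $m=s_2=0$ the *iid case*.

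*Growth condition on $p$.* We assume
$$p\to\infty,\qquad p\le n^\beta\ \text{ for some }\beta<4/\alpha-1. \tag{1.2}$$
Outside the iid case we also require $\beta<1/2$. This is no further restriction when $\alpha\ge8/3$.

### 1.3. Motivation and structure of this paper

We ask for which dimensions the diagonal describes almost all eigenvectors, and what happens when it no longer does. The answer is that heavy tails alone produce the Rosenzweig–Porter transition, with the dimension as the coupling constant. We treat the critical window as well, so no gap is left between the phases.

Section 2 introduces notation. Section 3 contains the results, and Section 4 their proofs. Two quoted theorems are stated in the Appendix.

## 2. More notation

*Normalizing sequences.* Let $n\mathbb P(|Z|>a_n)\to1$. Then $a_n^{-2}\sum_{t\le n}(Z_{1t}^2-1)$ converges in law to a centered $\alpha/2$-stable variable. Its density $g$ is continuous and positive on $\mathbb R$. The *critical dimension* is
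$$p_n^*=a_n^2/\sqrt n .$$
It lies strictly inside the range allowed in Section 1.2. Define $v\geq1$ by
$$v^2=\frac1{2\pi}\int_0^{2\pi}\widehat T(\theta)^2\,d\theta,\qquad \widehat T(\theta)=\frac1\tau\Big|\sum_lh_le^{\mathrm il\theta}\Big|^2\sum_{s=s_1}^{s_2}\cos s\theta .$$
For a real sequence $x_n\to x$ put
$$E=n+x_na_n^2,\qquad \rho_n=\frac{p\,g(x)}{a_n^2},\qquad \kappa_n=v\sqrt n\,\rho_n=v\,g(x)\,\frac p{p_n^*}.$$
Here $E$ is a point in the bulk, and $1/\rho_n$ will be the mean spacing there. The number $\kappa_n$ is the size of an off-diagonal entry of $\mathbf S$ in units of this spacing.

*Eigenvalues and eigenvectors.* The eigenvalues $\lambda_j$ of $\mathbf S$ are a.s. simple for large $n$. We denote the unit eigenvectors by $\mathbf u_j=(u_j(i))_{i\le p}$ and put
$$N_n=\sum_{j=1}^p\delta_{\rho_n(\lambda_j-E)} .$$

*The Gaussian model.* Let $(\Gamma_i)$ be a unit rate Poisson process on $\mathbb R$. For $K>0$, $\kappa\ge0$ and $\omega\in[0,2]$ let
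$$\mathbf R(K,\kappa,\omega)=\operatorname{diag}(\Gamma_i:|\Gamma_i|\le K)+\kappa\mathbf G .$$
The matrix $\mathbf G$ is symmetric with independent centered normal entries, of variance $1$ off the diagonal and $\omega$ on it. For $\omega=2$ it is a GOE matrix. We write $\mathrm{Sine}_1$ for the bulk limit process of the GOE with unit intensity.

## 3. Eigenvalues and eigenvectors in the bulk

### 3.1. Point process convergence

**Theorem 3.1 (The limit processes).** *For $\kappa\in[0,\infty)$, the eigenvalue point process of $\mathbf R(K,\kappa,0)$ converges in law, as $K\to\infty$, to a simple stationary point process $N^\kappa$ of unit intensity. The process $N^0$ is Poisson. With $N^\infty=\mathrm{Sine}_1$, the map from $\kappa\in[0,\infty]$ to the law of $N^\kappa$ is continuous and one-to-one.*

**Theorem 3.2 (Eigenvalues of $\mathbf S$).** *Assume the conditions of Section 1.2. If $\kappa_n\to\kappa\in[0,\infty]$, then*
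$$N_n\xrightarrow{d}N^\kappa$$
*in the vague topology. In particular, $N_n$ has a Poisson limit if and only if $p/p_n^*\to0$, and the limit $\mathrm{Sine}_1$ if and only if $p/p_n^*\to\infty$.*

The tail index, the noise distribution, the filter, the lags and the location $x$ enter the limit only through the number $\kappa$.

### 3.2. Eigenvectors

Let $(\xi_j)$ be the points of $N^\kappa$. Let $(G_j)$ be iid standard normal, independent of $N^\kappa$, and put
$$\Upsilon_\kappa=\sum_j G_j^2/\xi_j^2 .$$

**Theorem 3.3 (Eigenvectors of $\mathbf S$).** *Under the conditions of Theorem 3.2, we have $0<\Upsilon_\kappa<\infty$ a.s. For every $R>0$ and every bounded continuous $F$,*
$$\frac1{2R}\,\mathbb E\sum_{j:\ \rho_n|\lambda_j-E|\le R}\ \sum_{i=1}^pu_j(i)^2\,F\Big(\frac{1-u_j(i)^2}{\kappa_n^2\,u_j(i)^2}\Big)\longrightarrow\mathbb EF(\Upsilon_\kappa).$$

In words, a coordinate drawn according to the weights $u_j(i)^2$ has weight approximately $(1+\kappa_n^2\Upsilon_\kappa)^{-1}$.

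For a unit vector $\mathbf u$, let $\ell(\mathbf u)$ be the least number of coordinates that carry half of its squared norm.

**Corollary 3.4.** *Assume the conditions of Section 1.2, and choose $\mathbf u$ uniformly among $\mathbf u_1,\dots,\mathbf u_p$.*

1. *$\|\mathbf u\|_\infty\to1$ in probability if and only if $p/p_n^*\to0$.*
2. *$\|\mathbf u\|_\infty\to0$ in probability if and only if $p/p_n^*\to\infty$.*
3. *The ratio $\ell(\mathbf u)/(1+(p/p_n^*)^2)$ and its reciprocal are tight.*

For $\kappa=0$, Campbell's formula gives $\mathbb Ee^{-s\Upsilon_0}=e^{-2\sqrt{2s}}$, that is, $\Upsilon_0\overset d=4/G_1^2$. In the localized phase, the distance from a typical eigenvector to the nearest signed coordinate vector thus behaves like $2\kappa_n/|G_1|$.

**Example 3.5.** Take $t$-distributed noise with three degrees of freedom and $p\sim n^\beta$. Then $p_n^*\asymp n^{1/6}$. For $\beta<1/6$ the bulk statistics are Poisson, and almost all eigenvectors are close to coordinate vectors. For $1/6<\beta<1/3$ the statistics are those of the GOE, and $\ell(\mathbf u)$ is of order $n^{2\beta-1/3}$. This number diverges but is a vanishing fraction of $p$. By [15], the leading eigenvectors are localized in both cases.

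**Remark 3.6.** Condition (1.2) ends at $p\approx(p_n^*)^2$, where the order of $\ell(\mathbf u)$ reaches $p$. We do not treat larger $p$. We also leave open two cases that [15] covers for the leading eigenvectors: $\alpha\le2$, and dependence between the rows.

## 4. Proofs

### 4.1. Sketch of the proofs

In units of the spacing, $\mathbf S-E$ is essentially $\mathbf D+\kappa_n\mathbf W$, where $\mathbf D$ is diagonal and $\mathbf W$ has entries of order one. The spectral norm of $\kappa_n\mathbf W$ is far too large for Weyl's inequality. We therefore use a norm that discounts rows whose diagonal entry is far from $E$. In Section 4.3 we show that these rows only translate the spectrum near $E$. As long as $\kappa_n$ is below a small power of $n$, the remaining rows are few enough for a central limit theorem (Sections 4.4 and 4.5).

For larger $\kappa_n$ we need a local law, and we obtain it from a change of variables. Every row contains a large entry that moves one diagonal entry of $\mathbf S$ and little else. Replacing this entry by an eigenvalue as the variable of integration gives an exact identity (Section 4.6). The identity yields the local law, hence GOE statistics (Section 4.7), and also the law of the eigenvectors (Section 4.8).

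### 4.2. Preliminaries

We have $\mathbf S=\mathbf Z\mathbf T\mathbf Z'$, where $\mathbf Z$ has iid entries and $n+m_0$ columns, with $m_0=m+s_2$. The matrix $\mathbf T$ is symmetric, has bounded entries and has bandwidth $m_0$. Apart from $O(1)$ entries, it is the Toeplitz matrix with symbol $\widehat T$. In particular $T_{tt}=1$ and $(\mathbf T^2)_{tt}=v^2$ for all but $O(1)$ indices $t$.

Rows with single non-zero entries that are far apart make $\mathbf S$ diagonal. Hence the discriminant of $\mathbf S$ is a non-zero polynomial in $\mathbf Z$, and the spectrum is a.s. simple.

We rename $n+m_0$ as $n$, which changes $x_n$ by $o(1)$. Put $a=a_n^2$ and $b=\|\mathbf T\|_F$, so that $b^2=v^2n+O(1)$. Fix $r\in(2,\alpha)$. The letters $c,C$ denote positive constants. By (1.1) and (1.2),
$$n^{1/2+c}\le a\le n^{1-c},\qquad np\le n^{-c}a^2,\qquad p\le n^{-c}a. \tag{4.1}$$

Let $\mathbf z_i$ be the rows of $\mathbf Z$, let $D_i=\|\mathbf z_i\|^2$, and let $g_n$ be the density of $(D_1-n)/a$. Then
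$$g_n\to g\ \text{ uniformly},\qquad \|g_n'\|_\infty\le C. \tag{4.2}$$
Indeed, the characteristic function $\widehat\mu$ of $Z^2$ satisfies $1-|\widehat\mu(t)|\ge c\,\mathbb P(Z^2>1/|t|)$ for small $t$. It also satisfies $|\widehat\mu(t)|\le C|t|^{-1/2}$, by van der Corput's lemma, and its modulus stays away from $1$ outside neighborhoods of the origin. By the Potter bounds, the integral of $(1+|t|)|\widehat\mu(t/a)|^n$ over $|t|>A$ tends to zero as $A\to\infty$, uniformly for large $n$. Fourier inversion gives (4.2).

From now on we use the asymptotically equivalent parameters
$$\rho=p\,g_n(x_n)/a,\qquad \kappa=\rho b,$$
and we denote the limit of $\kappa$ by $\kappa_\infty$. Put $d_i=\rho(D_i-E)$. If $\varphi\ge0$ and $\Phi\ge0$ depends on at most $2n/3$ coordinates of $\mathbf z_1$, then
$$p\,\mathbb E[\varphi(d_1)\Phi]\le C\,\mathbb E\Phi\int_{\mathbb R}\varphi . \tag{4.3}$$
This follows by applying (4.2) to the remaining coordinates.

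Finally, write
$$\rho(\mathbf S-E)=\mathbf D+\kappa\mathbf W+\boldsymbol\Xi_0,\qquad \mathbf D=\operatorname{diag}(d_i), \tag{4.4}$$
where $W_{ij}=\mathbf z_i'\mathbf T\mathbf z_j/b$ for $i\ne j$ and $W_{ii}=\sum_{t\ne u}T_{tu}Z_{it}Z_{iu}/b$. The matrix $\boldsymbol\Xi_0$ is diagonal with entries $\rho\sum_t(T_{tt}-1)Z_{it}^2$.

### 4.3. Removal of the distant rows

For a diagonal matrix $\mathbf D=\operatorname{diag}(d_i)$ put
$$q_i=\frac1{1\vee|d_i|},\qquad \mathbf Q=\operatorname{diag}(q_i^{1/2}),\qquad\|\mathbf B\|_Q=\|\mathbf Q\mathbf B\mathbf Q\| .$$
We consider two cases.

- **(S)** $\mathbf D$ and $\mathbf W$ are as in (4.4), $\Lambda=\log n$, and $K\le p$.
- **(G)** $\mathbf D$ is deterministic, $\mathbf W$ is the Gaussian matrix $\mathbf G$ of Section 2, and $\Lambda=1\vee\operatorname{tr}\mathbf Q^2$.

In case (S), (4.3) gives
$$p\,\mathbb E[q_1\Phi]\le C\Lambda\,\mathbb E\Phi,\qquad p\,\mathbb E[q_1^\gamma\mathbf 1_{\{|d_1|>K\}}\Phi]\le CK^{1-\gamma}\,\mathbb E\Phi,\quad\gamma>1 . \tag{4.5}$$
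For the first bound, use $q_1\le1/p$ on $\{|d_1|>p\}$.

**Lemma 4.1.** *There is $c_0\in(0,1)$ with the following property. Let $K\geq1$ and $\boldsymbol\Phi=\operatorname{diag}(\varphi_i)$, where $\varphi_i=\varphi(d_i)$ and $|\varphi(d)|\le|d|^{-1}\mathbf 1_{\{|d|>K\}}$. Then in both cases*
$$\mathbb E\|\mathbf W\|_Q^2\le C\Lambda^2,\qquad \mathbb E\|\mathbf W\boldsymbol\Phi\mathbf W-(\operatorname{tr}\boldsymbol\Phi)\mathbf I\|_Q\le C\Lambda^2K^{-c_0}.$$

*Proof.* Consider case (S). By symmetry, $\mathbb E[\varphi_1\mathbf z_1\mathbf z_1']=\mathbb E[\varphi_1Z_{11}^2]\,\mathbf I$, and the same holds with $q_1$ in place of $\varphi_1$. By (4.5), $\sum_{i,j}\mathbb E[q_iq_jW_{ij}^2]\le C\Lambda^2$. This proves the first bound.

The terms of $\mathbf W\boldsymbol\Phi\mathbf W$ that involve the diagonal of $\mathbf W$ have $Q$-norm at most $2\max_i|\varphi_iW_{ii}|\,\|\mathbf Q\mathbf W\mathbf Q\|_F$. Since $\sum_i\mathbb E[\varphi_i^2W_{ii}^2]\le C/K$, they contribute at most $C\Lambda K^{-1/2}$. We may therefore set $W_{ii}=0$.

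*Off-diagonal part.* Its weighted Frobenius norm has second moment
$$\sum_{i\ne j}\ \sum_{k,l\notin\{i,j\}}\mathbb E[q_iq_j\varphi_k\varphi_lW_{ik}W_{kj}W_{jl}W_{li}].$$
The terms with $k\ne l$ sum to at most $C\Lambda^4\operatorname{tr}\mathbf T^4/b^4\le C\Lambda^4/n$. The terms with $k=l$ sum to at most $C\Lambda^2p\,\mathbb E[(\varphi_1D_1/n)^2]$. Since $D_1=E+d_1/\rho$, we have $|\varphi_1|D_1/n\le C|\varphi_1|+C/p$. So this second sum is at most $C\Lambda^2/K$.

*Diagonal part.* Its $Q$-norm is at most $\sum_iq_i|\sum_{k\ne i}\varphi_kW_{ik}^2-\operatorname{tr}\boldsymbol\Phi|$. Condition on $\mathbf z_i$ and put $\chi_i=\|\mathbf T\mathbf z_i\|^2/b^2$. The variables $\varphi_kW_{ik}^2$, $k\neq i$, are then iid with mean $\chi_i\mathbb E[\varphi_kD_k/n]$. By the inequalities of Khintchine and Jensen and by (4.5), their absolute moments of order $r/2$ are at most $C\chi_i^{r/2}K^{1-r/2}/p$.

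By the von Bahr–Esseen inequality, their sum is within $C\chi_iK^{2/r-1}$ of its mean in $L^1$. Also, $\operatorname{tr}\boldsymbol\Phi$ is within $CK^{-1/2}$ of $(p-1)\mathbb E\varphi_k$. To compare the two means we use
$$p\,\mathbb E\big[q_1|D_1/n-1|\big]+p\,\mathbb E\big[q_1|\chi_1-1|\big]\le C\Lambda a/n .$$
The bound on the first term follows from $|D_1-n|\le Ca+|d_1|/\rho$. For the second term, note that $\|\mathbf T\mathbf z_1\|^2-v^2D_1$ consists of $O(1)$ squares and $O(n)$ cross products. The cross products are orthogonal given the absolute values, so (4.5) applies. In view of (4.1), this proves case (S).

In case (G) we use the same decomposition. The terms with $k\ne l$ vanish. All other terms are bounded by second moments, using $\sum_k\varphi_k^2\le\Lambda/K$. ∎

For a symmetric matrix $\mathbf A$, let $n_{\mathbf A}(y)$ be the number of its eigenvalues above $y$. We write $\mathbf A\approx_\eta\mathbf B$ if there is an integer $k$ such that
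$$n_{\mathbf B}(y+\eta)\le n_{\mathbf A}(y)-k\le n_{\mathbf B}(y-\eta),\qquad|y|\le1/\eta .$$
For $\phi\in C_c^1(\mathbb R)$ we have $\operatorname{tr}\phi(\mathbf A)=\int\phi'\,n_{\mathbf A}$. For small $\eta$, the relation $\mathbf A\approx_\eta\mathbf B$ therefore implies
$$|\operatorname{tr}\phi(\mathbf A)-\operatorname{tr}\phi(\mathbf B)|\le C_\phi\,\eta\,\#\{\text{eigenvalues of }\mathbf B\text{ within distance 1 of }\operatorname{supp}\phi\}. \tag{4.6}$$

Let $\mathbf H=\mathbf D+\kappa\mathbf W$, and let $\mathbf H_K$ be its principal submatrix on $\{i:|d_i|\le K\}$. Put
$$\vartheta=\kappa^2\sum_{|d_i|>K}d_i^{-1}.$$

**Proposition 4.2.** *There is $\nu\in(0,1/100)$ such that the following holds in both cases. If $K$ is large and $\kappa,\Lambda\le K^\nu$, then with probability at least $1-CK^{-\nu}$,*
$$\mathbf H+\boldsymbol\Xi\ \approx_{K^{-\nu}}\ \mathbf H_K-\vartheta$$
*for all symmetric $\boldsymbol\Xi$ with $\|\boldsymbol\Xi\|_Q\le1/K$.*

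*Proof.* Put $L=K^\nu$, $K_0=L^{6/c_0}$ and $\delta=L^5K^{-c_0/2}$. Let $\mathbf P_J$ be the projection onto the coordinates with $|d_i|>J$. By Lemma 4.1 and Markov's inequality, outside an event of probability $C/L$,
$$\operatorname{tr}\mathbf Q^2\le L^2,\qquad\|\kappa\mathbf W\|_Q\le L^3,\qquad\kappa^2\|\mathbf W\boldsymbol\Phi\mathbf W-(\operatorname{tr}\boldsymbol\Phi)\mathbf I\|_Q\le L^5J^{-c_0}.$$
Here $J\in\{K_0,K\}$, and $\boldsymbol\Phi$ is either $\mathbf P_J\mathbf D^{-1}$ or $\mathbf P_J\mathbf Q^2$. In particular $|\vartheta|\le L^4$. The second choice of $\boldsymbol\Phi$ gives
$$\|\kappa\mathbf P_J\mathbf W\mathbf P_J\|_Q^2\le L^5J^{-c_0}+L^4/J\le2L^5J^{-c_0}. \tag{4.7}$$

Fix $|y|\le L$. By (4.7), the block of $\mathbf H+\boldsymbol\Xi-y$ on $\{|d_i|>K\}$ equals $\mathbf Q^{-1}(\operatorname{sgn}\mathbf D+O(\delta))\mathbf Q^{-1}$, where $O(\delta)$ refers to the spectral norm. Its inverse is $\mathbf D^{-1}+\mathbf Q\,O(\delta)\,\mathbf Q$, and its number $k$ of positive eigenvalues does not depend on $y$. Its Schur complement is therefore
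$$\mathbf H_K-\vartheta-y+\boldsymbol\Xi_y,\qquad\|\boldsymbol\Xi_y\|_Q\le CL^6\delta .$$
Additivity of inertia gives $n_{\mathbf H+\boldsymbol\Xi}(y)=k+n_{\mathbf H_K+\boldsymbol\Xi_y}(y+\vartheta)$.

It remains to remove $\boldsymbol\Xi_y$. Let $t\in[0,1]$, and let $\mathbf u$ be a unit eigenvector of $\mathbf H_K+t\boldsymbol\Xi_y$ whose eigenvalue has modulus at most $K_0/4$. Put $\mathbf w=\mathbf Q^{-1}\mathbf u$ and $\mathbf P=\mathbf P_{K_0}$. Multiplying the eigenvalue equation by $\mathbf P\mathbf Q$ and using (4.7), we get
$$\|\mathbf P\mathbf w\|\le\tfrac12\|\mathbf P\mathbf w\|+2L^3\|(\mathbf I-\mathbf P)\mathbf w\| .$$
Since $\|(\mathbf I-\mathbf P)\mathbf w\|^2\le K_0$, it follows that $\|\mathbf w\|^2\le CL^6K_0$. As $t$ varies, the eigenvalue thus moves with speed
$$|\mathbf u'\boldsymbol\Xi_y\mathbf u|\le CL^{12}K_0\,\delta\le1/L,$$
provided $\nu$ is small. Since $|y+\vartheta|+1\le K_0/4$, this proves the claim. ∎

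### 4.4. The Gaussian model

Fix $0\le\phi\in C_c^1(\mathbb R)$ and write $\mathcal L(\mathbf A)=\mathbb E\exp(-\operatorname{tr}\phi(\mathbf A))$. For any symmetric $\mathbf B$ and any interval $I$, spectral averaging [21, 25] gives
$$\int\mathbf e_1'\,\mathbf 1_I(\mathbf B+y\,\mathbf e_1\mathbf e_1')\,\mathbf e_1\,dy\le|I| .$$
Together with Mecke's formula for the Poisson process, this yields
$$\mathbb E\,\#\{\text{eigenvalues of }\mathbf R(K,\kappa,\omega)\text{ in }I\}\le|I|. \tag{4.8}$$

**Lemma 4.3.** *If $J$ is large, $K\ge J^2$, $\kappa\le J^\nu$ and $|s|\le\sqrt K$, then*
$$|\mathcal L(\mathbf R(K,\kappa,\omega)-s)-\mathcal L(\mathbf R(J,\kappa,0))|\le CJ^{-\nu/2}.$$

*Proof.* First let $K\le J^4$. The diagonal entries $d_i$ of $\mathbf R(K,\kappa,\omega)-s$ form a Poisson process with intensity $d\mapsto\mathbb P(|d+s-\kappa\sqrt\omega\,G_1|\le K)$. This intensity is $1-O(e^{-K})$ on $[-J,J]$.

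Condition on the $d_i$ and apply Proposition 4.2 with cutoff $J$ and a Gaussian matrix with zero diagonal. The requirement $\Lambda\le J^\nu$ fails with probability at most $CJ^{-\nu}\log J$. The shift $\vartheta$ has mean $O(\kappa^2K^{-1/2})$ and variance at most $2\kappa^4/J$. Hence $|\vartheta|\le J^{-\nu}$ outside an event of probability $CJ^{-\nu}$. Now (4.6) and (4.8) give the claim.

For general $K$, add these estimates along the sequence $J,J^2,J^4,\dots$ ∎

**Lemma 4.4.** *Let $\kappa\to\infty$, let $K=\kappa^A$ with fixed $A\ge4$, and let $|s|\le\sqrt K$. Let $d_1,\dots,d_M\in[-K,K]$ be deterministic. Assume that every subinterval of length $\kappa$ contains $(1+o(1))\kappa$ of these points, uniformly. If $\mathbf G$ is a GOE matrix, the eigenvalue process of $\operatorname{diag}(d_i)-s+\kappa\mathbf G$ converges in law to $\mathrm{Sine}_1$.*

*Proof.* We apply Theorem A.1 with
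$$V_i=(d_i-s)/M,\qquad t=\kappa^2/M,\qquad\eta_1=\kappa^{3/2}/M,\qquad\eta_2=M^{-1/8}.$$
We have $M\sim2K$. By the counting assumption, $\operatorname{Im}m_V(z)\asymp1$ for $|\operatorname{Re}z|\le\eta_2$ and $\eta_1\le\operatorname{Im}z\le10$. If also $\operatorname{Im}z\le\eta_2$, then $\operatorname{Im}m_V(z)\to\pi$ uniformly.

We still have to identify the density $\varrho_t(0)$. For $z=\mathrm i\eta$ put $\zeta=z+tm_t(z)$. Taking imaginary parts in $m_t(z)=m_V(\zeta)$ gives
$$M^{-1}\sum_i|V_i-\zeta|^{-2}\le1/t .$$
By the Cauchy–Schwarz inequality, $|\zeta-z|\le\sqrt t=o(\eta_2)$. Moreover $\operatorname{Im}\zeta>\eta_1$, since otherwise the left-hand side would be at least $c/\eta_1>1/t$. Letting $\eta\downarrow0$, we obtain $\varrho_t(0)\to1$.

Hence all correlation functions converge to those of $\mathrm{Sine}_1$, and they determine its law. ∎

By Lemma 4.3, $\mathcal L(\mathbf R(K,\kappa,0))$ converges as $K\to\infty$, locally uniformly in $\kappa\in[0,\infty)$. By (4.8), the eigenvalue processes are tight. So $N^\kappa$ exists and its law is continuous in $\kappa$. It is stationary because $s$ is arbitrary in Lemma 4.3. Clearly $N^0$ is Poisson.

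For $\kappa\to\infty$ take $J=\kappa^{1/\nu}$. The Poisson points in $[-J^2,J^2]$ satisfy the hypothesis of Lemma 4.4 with probability tending to one. We apply that lemma to $\mathbf R(J^2,\kappa,2)$, and then Lemma 4.3 twice. This shows that
$$\mathcal L(\mathbf R(K,\kappa,\omega)-s)\to\mathbb Ee^{-N^\infty(\phi)}\qquad\text{if }\kappa\to\infty,\quad K\ge\kappa^{2/\nu},\quad|s|\le\sqrt K. \tag{4.9}$$
In particular $N^\kappa\to N^\infty$ in law. The remaining assertions of Theorem 3.1 are proved in Section 4.8.

### 4.5. Proof of Theorem 3.2 for small and moderate $\kappa$

If $p\le(p_n^*)^{1/3}$, then $\|\kappa\mathbf W+\boldsymbol\Xi_0\|_F=O_{\mathbb P}(\kappa p)\to0$. The $d_i$ converge to a Poisson process by (4.2), and we are done. So assume $p>(p_n^*)^{1/3}$.

Let $K=n^{\delta}$ with a small $\delta>0$. In this subsection we assume
$$\kappa\le n^{\delta_0},\qquad\delta_0=\delta\nu/2 .$$
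By (4.5), $\mathbb E\|\boldsymbol\Xi_0\|_Q\le C\rho\log n=o(1/K)$. Hence Proposition 4.2 applies to (4.4). Moreover $\operatorname{var}\vartheta\le C\kappa^4/K\to0$, and $s=\mathbb E\vartheta$ satisfies $|s|\le\sqrt K$. We now compare $\mathbf H_K$ with $\mathbf R(K,\kappa,\omega)$ for $\omega=2(1-v^{-2})$.

By (4.2), the $d_i$ in $[-K,K]$ have intensity $1+O(K/p)$. Their point process is therefore within $O(K^2/p)=o(1)$ of the unit rate Poisson process in total variation. Condition on their index set, which we may assume has at most $3K$ elements. The corresponding rows are iid. By (4.3), the joint density of any $2n/3$ coordinates of such a row is at most $C$ times the unconditioned density.

Cut $\{1,\dots,n\}$ into blocks of length about $n^{c_1}$, where $c_1=(1-2/r)/2$. Let $\widetilde{\mathbf T}$ be $\mathbf T$ without the entries that join different blocks, and define $\widetilde{\mathbf W}$ accordingly. Then $\mathbb E(W_{ij}-\widetilde W_{ij})^2\le Cn^{-c_1}$.

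Now condition also on all $|Z_{it}|$. The vector $(\widetilde W_{ij})_{i\le j}$ is a sum of independent centered vectors, one for each block. Its coordinates are uncorrelated, with variances
$$V_{ij}=b^{-2}\sum_{t,u}\widetilde T_{tu}^2Z_{it}^2Z_{ju}^2\quad(i\ne j),\qquad V_{ii}=2b^{-2}\sum_{t\ne u}\widetilde T_{tu}^2Z_{it}^2Z_{iu}^2 .$$
Each sum splits into $O(1)$ sums whose terms involve disjoint variables and which use at most $2n/3$ coordinates per row. The density bound and the von Bahr–Esseen inequality give
$$\mathbb E|V_{ij}-1|+\mathbb E|V_{ii}-\omega|\le Cn^{-c}.$$

Each product in these sums has a bounded moment of order $r/2$. Hence the largest contribution of a single block to a given variance has mean at most $Cn^{c_1+2/r-1}=Cn^{-c_1}$. The third absolute moment of a centered quadratic form in random signs is at most $C$ times its variance to the power $3/2$. So, with probability tending to one, the third moments of the block vectors sum to at most $K^Cn^{-c}$.

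We apply Theorem A.2 and rescale each coordinate to have the exact variance $1$ or $\omega$. This gives a Gaussian matrix $\mathbf G$, independent of the $|Z_{it}|$, such that with probability tending to one
$$\|\mathbf H_K-\operatorname{diag}(d_i:|d_i|\le K)-\kappa\mathbf G\|\le K^Cn^{-c}.$$
The constants do not depend on $\delta$, so the right-hand side tends to zero for small $\delta$. With (4.6) and (4.8) we conclude that
$$\mathcal L(\rho(\mathbf S-E))-\mathcal L(\mathbf R(K,\kappa,\omega)-s)\to0 .$$
Lemma 4.3 finishes the proof if $\kappa_\infty<\infty$, and (4.9) does so if $\kappa_\infty=\infty$. ∎

### 4.6. A change of variables and the local law

The identity below is a form of spectral averaging. Its use for tail bounds follows the idea of the counting estimates in [9] and of bounded size-bias couplings [4].

In this subsection the noise may have any even density $f_0=f_{0,n}$ with $f_0/f\to1$ uniformly. The energy is then $E=n\mathbb EZ^2+(x+o(1))a$. *Overwhelming probability* means probability $1-O(n^{-A})$ for every $A$.

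**Pivots.** Fix a small $\epsilon>0$, and call an entry *large* if $|Z_{it}|>a_nn^{-\epsilon}$. A position $t$ is *free* for row $i$ if $T_{tt}=1$ and the columns within distance $m_0$ of $t$ contain no large entry other than possibly $Z_{it}$.

The *pivot* $t_i$ is the free position that maximizes $|Z_{it}|$, provided this maximum exceeds $a_n/\log n$. For a unit vector $\mathbf u$ put
$$w_i(\mathbf u)=u(i)\,\mathbf u'\mathbf Z\mathbf T\mathbf e_{t_i}/Z_{it_i},$$
and put $w_i=0$ if row $i$ has no pivot. We always have $|w_i|\le n$.

**Lemma 4.5.** *With overwhelming probability, $\sum_i|w_i(\mathbf u)-u(i)^2|\le n^{-c}$ for all unit vectors $\mathbf u$.*

*Proof.* By Chernoff's bound, with overwhelming probability there are at most $pn^{4\epsilon}=o(n)$ large entries. Suppose that the rows other than $i$ satisfy this bound, and condition on them. There are then at least $cn$ disjoint groups of $2m_0+1$ consecutive columns in which these rows have no large entry.

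Let $1\le k\le\log n$. Since $\alpha>2$, the center $t$ of a group is free and has $|Z_{it}|>a_n/k$ with probability at least $ck^2/n$. The groups are independent, so
$$\mathbb P(\text{no free }t\text{ has }|Z_{it}|>a_n/k\mid\text{other rows})\le e^{-ck^2}. \tag{4.10}$$
Thus, with overwhelming probability, every row has a pivot. Pivots lie in distinct columns.

Let $\widehat{\mathbf Z}$ be $\mathbf Z$ with its large entries set to zero. Let $\mathcal C$ be the set of columns within distance $m_0$ of a large entry. Then $\mathbf Z\mathbf T\mathbf e_{t_i}=Z_{it_i}\mathbf e_i+\widehat{\mathbf Z}\mathbf T\mathbf e_{t_i}$. By the Cauchy–Schwarz inequality,
$$\sum_i|w_i(\mathbf u)-u(i)^2|\le Ca_n^{-1}\log n\ \|\widehat{\mathbf Z}_{\mathcal C}\|,$$
where $\widehat{\mathbf Z}_{\mathcal C}$ consists of the columns in $\mathcal C$. Given the positions of the large entries, its entries are independent, centered and bounded by $a_nn^{-\epsilon}$. The matrix Bernstein inequality [22] gives
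$$\|\widehat{\mathbf Z}_{\mathcal C}\|\le(\sqrt p\,n^{2\epsilon}+a_nn^{-\epsilon})\log^3n$$
with overwhelming probability. Now use (4.1). ∎

**The identity.** Let $\mathbf Y$ be $\mathbf Z$ without its first row. Let $t$ be uniform on $\{1,\dots,n\}$ and independent of $\mathbf Z$. Let $\mathbf z$ be the first row with its $t$-th entry set to zero.

Denote by $\mathcal Y(\lambda)$ the set of $y$ for which the matrix with first row $\mathbf z+y\mathbf e_t$ has pivot $t_1=t$ and gives $\mathbf S$ the eigenvalue $\lambda$. The determinant of $\mathbf S-\lambda$ has degree at most two in $y$. Hence $|\mathcal Y(\lambda)|\le2$ for almost every $\lambda$. Put
$$\psi(y)=\frac{pn\,f_0(y)}{2\rho|y|},\qquad\Psi(\lambda)=\sum_{y\in\mathcal Y(\lambda)}\psi(y).$$

Let $F_{ij}$ be a bounded function of the spectrum, of $\lambda_j$ and of $u_j(i)^2$. For every bounded interval $I$,
$$\mathbb E\sum_{\lambda_j\in I}\sum_i|w_i(\mathbf u_j)|\,F_{ij}=\rho\int_I\mathbb E\sum_{y\in\mathcal Y(\lambda)}\psi(y)\,F^y\,d\lambda . \tag{4.11}$$
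Here $F^y$ is the value of $F$ for the modified matrix, the coordinate $1$ and the eigenvalue $\lambda$.

To prove (4.11), reduce to $i=1$ by exchangeability and split according to the value $t$ of the pivot. Then integrate over $y=Z_{1t}$. On $\{t_1=t\}$, first order perturbation theory gives $\partial\lambda_j/\partial y=2y\,w_1(\mathbf u_j)$. The substitution $y\mapsto\lambda_j$ yields (4.11).

**First bounds.** By the Potter bounds, $\psi(y)\le C(1\vee a_n/|y|)^6$ on $\mathcal Y(\lambda)$. Hence $\Psi\le C\log^6n$. By (4.10), applied without the group containing $t$, we also have
$$\mathbb E[\Psi^2\mid\mathbf Y]\le C\qquad\text{if }\mathbf Y\text{ has at most }pn^{4\epsilon}\text{ large entries}. \tag{4.12}$$

Let $\mathcal N_I$ be the number of eigenvalues of $\mathbf S$ in $I$. By interlacing, it differs by at most one from the corresponding number for $\mathbf Y\mathbf T\mathbf Y'$, whatever the first row is. Take $|I|=1/\rho$ and $F=\mathbf 1_{\{\mathcal N_I\ge k\}}$ in (4.11). Lemma 4.5 and (4.12) give
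$$k\,\mathbb P(\mathcal N_I\ge k)\le C\,\mathbb P(\mathcal N_I\ge k-2)+O(n^{-A}).$$
By iteration, for every interval $I\subset\mathbb R$ of length $1/\rho$,
$$\mathbb P(\mathcal N_I\ge k)\le Ce^{-k}+O(n^{-A}). \tag{4.13}$$

We call $\mathbf Y$ *good* if it has the following three properties.

1. It has at most $pn^{4\epsilon}$ large entries.
2. Every interval of length $1/\rho$ in $[E-a,E+a]$ contains at most $\log^2n$ eigenvalues of $\mathbf Y\mathbf T\mathbf Y'$.
3. $\|\mathbf Y(\mathbf T-\mathbf I)\mathbf Y'\|+\|\mathbf Y(\mathbf T^2-v^2\mathbf T)\mathbf Y'\|\le n^{1-c}$.

Property 3 is trivial in the iid case. Otherwise, the two middle factors are banded and have only $O(1)$ non-zero diagonal entries. The Frobenius norms of the products then have mean $O(p\sqrt n)$, and we have assumed $\beta<1/2$. So $\mathbf Y$ is good with probability at least $1-n^{-c}$, and the same holds for $\mathbf Z$.

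Denote the eigenpairs of $\mathbf Y\mathbf T\mathbf Y'$ by $(\widetilde\lambda_j,\widetilde{\mathbf u}_j)$. Property 2 implies
$$\sum_j\big(1\vee\rho|\widetilde\lambda_j-\lambda|\big)^{-1}\le C\log^3n,\qquad|\lambda-E|\le a/2. \tag{4.14}$$

Put $\mathcal S_n=(\|\mathbf z\|^2-n\mathbb EZ^2)/a$ and $\mathcal M_n=\|\mathbf z\|_\infty^2/a$. This pair converges in law to $(\mathcal S,\mathcal M)$, the compensated sum and the maximum of a Poisson process on $(0,\infty)$ with intensity $\frac\alpha2y^{-1-\alpha/2}$.

**Lemma 4.6.** *Fix a sequence of good matrices $\mathbf Y$, and numbers $\lambda=E+o(a)$ with $\min_j\rho|\widetilde\lambda_j-\lambda|\ge n^{-\epsilon}$. Then the elements of $\mathcal Y(\lambda)$ are $O_{\mathbb P}(\sqrt a)$, and*
$$\Psi(\lambda)=\frac{\alpha}{2g(x)}(x-\mathcal S_n)^{-1-\alpha/2}\,\mathbf 1_{\{x-\mathcal S_n>\mathcal M_n\}}+o_{\mathbb P}(1),\qquad\mathbb E[\Psi(\lambda)\mid\mathbf Y]\to1 .$$

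*Proof.* By the Schur complement formula, $\lambda$ is an eigenvalue if and only if
$$\lambda=(\mathbf z+y\mathbf e_t)'(\mathbf T-\mathbf A)(\mathbf z+y\mathbf e_t),\qquad\mathbf A=\sum_j\frac{\mathbf T\mathbf Y'\widetilde{\mathbf u}_j\widetilde{\mathbf u}_j'\mathbf Y\mathbf T}{\widetilde\lambda_j-\lambda}. \tag{4.15}$$
Let $\mathbf A_+$ be the same sum with $|\widetilde\lambda_j-\lambda|$ in the denominators. By property 3, $\|\mathbf T\mathbf Y'\widetilde{\mathbf u}_j\|^2\le C(n+|\widetilde\lambda_j-\lambda|)$. Hence (4.14) and (4.1) give
$$\operatorname{tr}\mathbf A_+\le Cp+C\rho\,n^{1+2\epsilon}=o(a).$$
By Markov's inequality, $\mathbf z'\mathbf A_+\mathbf z=o_{\mathbb P}(a)$ and $\mathbf e_t'\mathbf A_+\mathbf e_t=o_{\mathbb P}(1)$. Also, $\mathbf z'\mathbf T\mathbf z=\|\mathbf z\|^2+O_{\mathbb P}(\sqrt n)$ and $\mathbf e_t'\mathbf T\mathbf z=O_{\mathbb P}(1)$. Equation (4.15) thus reads
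$$(1+o_{\mathbb P}(1))\,y^2/a+o_{\mathbb P}(1)\,y/\sqrt a=x-\mathcal S_n+o_{\mathbb P}(1).$$

With probability tending to one, both $t$ and the position of the largest entry of $\mathbf z$ are free. The pivot condition then becomes $y^2>a\mathcal M_n$. We have $\mathbb P(\mathcal S+\mathcal M=x)=0$, because $\mathcal S$ has a continuous law given $\mathcal M$. Regular variation gives
$$na\,f_0(y)/|y|\sim\tfrac\alpha2(y^2/a)^{-1-\alpha/2}\qquad\text{for }y^2\asymp a .$$
The first two claims follow.

For the last claim, decompose the density $g_n$ according to the largest summand. For the noise density $f$ this gives
$$g_n(x)=\mathbb E\Big[\frac{na\,f(y)}{y}\,\mathbf 1_{\{x-\mathcal S_n>\mathcal M_n\}}\Big],\qquad y=\sqrt{a(x-\mathcal S_n)} .$$
The integrands are uniformly integrable, since $\mathbb P(\mathcal M_n\le u)=\mathbb P(Z^2\le au)^{n-1}$. Letting $n\to\infty$ shows that the limit law of $\Psi$ has mean one. Now use (4.12). ∎

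**Proposition 4.7 (Local law).** *Let $I$ be an interval within distance $o(a)$ of $E$, with $1\le\mu=\rho|I|=o(p)$. Then $\mathbb E\mathcal N_I\sim\mu$, and for each $\eta\in(0,1)$,*
$$\mathbb P(|\mathcal N_I-\mu|>\eta\mu)\le C_\eta\big(e^{-c_\eta\mu}+n^{-c}\big).$$

*Proof.* For good $\mathbf Y$, the values of $\lambda$ excluded in Lemma 4.6 make up a fraction $O(n^{-\epsilon}\log^2n)$ of $I$. Therefore $\rho\int_I\mathbb E[\Psi\mid\mathbf Y]\,d\lambda\sim\mu$, uniformly over good $\mathbf Y$. The choice $F=1$ in (4.11) gives the mean.

The choices $F=\mathbf 1_{\{\mathcal N_I\ge k\}}$ and $F=\mathbf 1_{\{\mathcal N_I\le k\}}$, together with interlacing, give
$$\begin{aligned}k\,\mathbb P(\mathcal N_I\ge k)&\le(1+o(1))\,\mu\,\mathbb P(\mathcal N_I\ge k-2)+\mu n^{-c},\\ \mu\,\mathbb P(\mathcal N_I\le k-2)&\le(1+o(1))\,k\,\mathbb P(\mathcal N_I\le k)+\mu n^{-c}.\end{aligned}$$
Beyond $(1\pm\eta/2)\mu$, each step of length two thus multiplies the tail probability by at most $1-\eta/4$, up to an additive error $n^{-c}$. Iteration finishes the proof. ∎

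### 4.7. Proof of Theorem 3.2 for large $\kappa$

Assume now that $\kappa>n^{\delta_0}$. For a small $\delta_1\le\delta_0/4$ put
$$K=n^{\delta_1},\qquad\kappa_1=K^\nu,\qquad\sigma=\frac{\kappa_1}{\sqrt2\,\kappa}\le n^{-\delta_0/2}.$$
The exponents $c$ in the error terms $n^{-c}$ below do not depend on $\delta_1$.

*A Gaussian component.* We use the reverse heat flow of [12]. Let
$$f_0=\sum_{k<k_0}\frac{(-\sigma^2/2)^k}{k!}\,f^{(2k)} .$$
By (1.1), $f_0$ is an even probability density with variance $1-\sigma^2$, and $f_0/f=1+O(\sigma^2)$. The derivative with respect to $\sigma^2$ of $f_0*N(0,\sigma^2)$ telescopes to a single term, whose $L^1$-norm is $O(\sigma^{2k_0-2})$. For large $k_0$, this convolution is therefore within $n^{-3}$ of $f$ in $L^1$.

Up to an error $o(1)$ in total variation, we may thus assume that $\mathbf Z=\mathbf Z_0+\sigma\mathbf N$. Here the entries of $\mathbf Z_0$ have density $f_0$, and $\mathbf N$ is an independent standard Gaussian matrix.

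*Reduction to the Gaussian model.* Condition on $\mathbf Z_0$, which we may assume to be good. Write $\mathbf Z_0\mathbf T\mathbf Z_0'=\mathbf U\operatorname{diag}(\lambda_i^0)\mathbf U'$. Put $E_0=E-\sigma^2\operatorname{tr}\mathbf T$, and now let
$$d_i=\rho(\lambda_i^0-E_0),$$
with $\mathbf D$ and $\mathbf Q$ defined accordingly. Section 4.6 applies to $\mathbf Z_0$ at the energy $E_0$. In particular $\operatorname{tr}\mathbf Q^2\le C\log^3n$ by (4.14).

Use the polar decomposition $\mathbf U'\mathbf Z_0\mathbf T=b\,\boldsymbol\Sigma^{1/2}\mathbf O$, where $\mathbf O\mathbf O'=\mathbf I$. The $p\times p$ matrix $\mathbf N_1=\mathbf O\mathbf N'\mathbf U$ is standard Gaussian, so $\mathbf G=(\mathbf N_1+\mathbf N_1')/\sqrt2$ is a GOE matrix. Expanding $\mathbf S$, we get
$$\rho\,\mathbf U'(\mathbf S-E)\mathbf U=\mathbf D+\kappa_1\mathbf G+\boldsymbol\Xi,$$
where
$$\boldsymbol\Xi=\frac{\kappa_1}{\sqrt2}\Big[(\boldsymbol\Sigma^{1/2}-\mathbf I)\mathbf N_1+\mathbf N_1'(\boldsymbol\Sigma^{1/2}-\mathbf I)\Big]+\rho\sigma^2\,\mathbf U'\big(\mathbf N\mathbf T\mathbf N'-(\operatorname{tr}\mathbf T)\mathbf I\big)\mathbf U .$$

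By property 3, $\boldsymbol\Sigma$ is within $Cn^{-c}$ of $\operatorname{diag}(v^2\lambda_i^0/b^2)$ in spectral norm. Since $\boldsymbol\Sigma\ge0$, the same is true with the positive part of this diagonal matrix. Moreover,
$$\sum_iq_i\,|v^2\lambda_i^0/b^2-1|\le C(\sigma^2+a/n)\log^3n .$$
The matrix square root is Hölder continuous of order $1/2$ in spectral norm. It follows that $\|\mathbf Q(\boldsymbol\Sigma^{1/2}-\mathbf I)\|_F\le n^{-c}$. Computing second moments gives
$$\mathbb E[\|\boldsymbol\Xi\|_Q\mid\mathbf Z_0]\le C\kappa_1n^{-c}\|\mathbf Q\|_F+C\kappa\sigma^2\operatorname{tr}\mathbf Q^2=o(1/K)$$
for small $\delta_1$. Case (G) of Proposition 4.2 now shows that, with probability tending to one,
$$\rho(\mathbf S-E)\approx_{K^{-\nu}}(\mathbf D+\kappa_1\mathbf G)_K-\vartheta .$$
The shift $\vartheta$ depends only on $\mathbf Z_0$, and $|\vartheta|\le\sqrt K$.

*Conclusion.* Apply Proposition 4.7 to $\mathbf Z_0$ on each interval of a partition of $[-K,K]$ into pieces of length about $\sqrt{\kappa_1}$, in the scale of the $d_i$. The total failure probability is at most
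$$C_\eta K\big(e^{-c_\eta\sqrt{\kappa_1}}+n^{-c}\big)\to0 .$$
So the $d_i$ in $[-K,K]$ satisfy the hypothesis of Lemma 4.4 with probability tending to one. That lemma and (4.6) give $N_n\xrightarrow{d}\mathrm{Sine}_1$.

By passing to subsequences, this result and Section 4.5 cover all sequences $(\kappa_n)$. The two equivalences in Theorem 3.2 follow from the injectivity proved below. ∎

### 4.8. Proofs of Theorem 3.3, Theorem 3.1 and Corollary 3.4

By (4.13), the eigenvalue counts in intervals of length $O(1/\rho)$ are uniformly integrable. Theorem 3.2 and Proposition 4.7 therefore show that $N^{\kappa_\infty}$ has unit intensity and a.s. infinitely many points on each half-line. Hence $0<\Upsilon_{\kappa_\infty}<\infty$ a.s. Every value $\kappa_\infty\in[0,\infty]$ occurs for a suitable sequence $p$.

**Proof of Theorem 3.3.** By Lemma 4.5, we may replace the weights $u_j(i)^2$ by $|w_i(\mathbf u_j)|$ and apply (4.11). Fix $s\in[-R,R]$ and $\lambda=E+s/\rho$. For $y\in\mathcal Y(\lambda)$ put
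$$\xi_j^n=\rho(\widetilde\lambda_j-\lambda),\qquad\mathbf r_j=\mathbf T\mathbf Y'\widetilde{\mathbf u}_j/b,\qquad\zeta_j=\mathbf r_j'(\mathbf z+y\mathbf e_t).$$
Let $\mathbf u$ be the eigenvector belonging to $\lambda$. Solving the eigenvalue equation for its last $p-1$ coordinates gives
$$\frac{1-u(1)^2}{\kappa^2u(1)^2}=\sum_j\frac{\zeta_j^2}{(\xi_j^n)^2}. \tag{4.16}$$
By Theorem 3.2, applied to $\mathbf Y$ at the energy $\lambda$, the points $\xi_j^n$ converge to $N^{\kappa_\infty}$. In particular, the assumptions of Lemma 4.6 hold with probability tending to one.

*Distant terms.* For good $\mathbf Y$ we have $\|\mathbf r_j\|^2\le C(1+|\xi_j^n|/p)$. Given $\mathbf Y$,
$$\mathbb E(\mathbf r_j'\mathbf z)^2\le\|\mathbf r_j\|^2,\qquad\mathbb E(\mathbf r_j'\mathbf e_t)^2=\|\mathbf r_j\|^2/n .$$
By (4.13), $\mathbb E\sum_{|\xi_j^n|>J}(\xi_j^n)^{-2}\le C/J$. Also $y^2=O_{\mathbb P}(a)=o_{\mathbb P}(n)$. Hence the terms of (4.16) with $|\xi_j^n|>J$ contribute $O_{\mathbb P}(1/J)$, uniformly in $J$. For the remaining indices, $\zeta_j=\mathbf r_j'\mathbf z+o_{\mathbb P}(1)$.

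*Near terms.* For $|\xi_j^n|\le J$, property 3 shows that the $\mathbf r_j$ are asymptotically orthonormal and that $\|\mathbf Y'\widetilde{\mathbf u}_j\|^2\sim n$. We claim that $\|\mathbf r_j\|_\infty\to0$ in probability.

Call a column $\mathbf y$ of $\mathbf Y$ *short* if $\|\mathbf y\|^2\le pn^\epsilon$. By symmetry, $\mathbb E[\mathbf y\mathbf y'\mathbf 1_{\{\text{short}\}}]=(1-o(1))\mathbf I$. By the matrix Chernoff inequality [22], with probability tending to one the sum of $\mathbf y\mathbf y'$ over the short columns is at least $(1-o(1))n\mathbf I$. The other columns thus contribute $o(n)$ in total to $\|\mathbf Y'\widetilde{\mathbf u}_j\|^2$. Each short column contributes at most $pn^\epsilon=o(n)$. Since $\mathbf T$ is banded, the claim follows.

The claim and the bound $\mathbb E|Z|^r<\infty$ imply that, in probability,
$$\sum_u r_j(u)r_k(u)z(u)^2\to\delta_{jk},\qquad\max_u|r_j(u)z(u)|\to0 .$$
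Now condition on $\mathbf Y$, on $t$ and on all $|z(u)|$. By Lindeberg's theorem for the random signs, the $\mathbf r_j'\mathbf z$ are asymptotically independent and standard normal.

It follows that (4.16) converges in law to $\Upsilon_{\kappa_\infty}$, asymptotically independently of $(\mathcal S_n,\mathcal M_n)$. By Lemma 4.6 and (4.12), the integrand in (4.11) tends to $\mathbb EF(\Upsilon_{\kappa_\infty})$. Dominated convergence in $s$ finishes the proof. ∎

**End of the proof of Theorem 3.1.** It remains to prove simplicity and injectivity. In the setting above, let $\lambda+\gamma/\rho$ be the next eigenvalue after $\lambda$. By interlacing, $\gamma$ lies between the first two positive points $\xi_1^n\le\xi_2^n$. Subtracting the equations (4.15) for the two eigenvalues gives
$$\frac\gamma{\kappa^2}+\sum_j\zeta_j^2\Big(\frac1{\xi_j^n-\gamma}-\frac1{\xi_j^n}\Big)=0. \tag{4.17}$$
On $(\xi_1^n,\xi_2^n)$, the left-hand side increases strictly from $-\infty$ to $\infty$.

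The estimates just proved show that $\gamma$ converges in law to $\gamma(\kappa_\infty)$, the root of (4.17) with $\xi_j,G_j,\kappa_\infty$ in place of $\xi_j^n,\zeta_j,\kappa$. This root is to be read as $\xi_1$ if $\kappa_\infty=0$ or $\xi_1=\xi_2$. By (4.11), its law is the law of the gap following a typical point of $N^{\kappa_\infty}$. Since $\gamma(\kappa_\infty)\ge\xi_1>0$, the process is simple.

For fixed $(\xi_j,G_j)$ with $\xi_1<\xi_2$, the root is strictly increasing in $\kappa_\infty\in[0,\infty]$. Suppose that $N^\kappa\overset d=N^{\kappa'}$ with $\kappa<\kappa'$. Using the same $(\xi_j,G_j)$ for both, we obtain $\gamma(\kappa)<\gamma(\kappa')$ a.s. But both variables have the gap law of the same process, which is a contradiction. ∎

**Proof of Corollary 3.4.** We may assume that $p/p_n^*\to\varkappa\in[0,\infty]$. Given $\mathbf u$, let $U$ be the weight $u(i)^2$ of a coordinate drawn according to these weights.

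Theorem 3.3 holds for all convergent sequences $(x_n)$, and hence locally uniformly in $x$. Cover $[n-Aa,n+Aa]$ by intervals of length of order $a/p$, sum over them, and let $A\to\infty$. Since $\int g=1$, no mass is lost. Hence $(p_n^*/p)^2(1/U-1)$ converges in law to the mixture of the variables
$$v^2g(x)^2\,\Upsilon_{v\varkappa g(x)}$$
with respect to $g(x)\,dx$. This mixture is concentrated on $(0,\infty)$.

So $U\to1$ in probability if and only if $\varkappa=0$, and $U\to0$ in probability if and only if $\varkappa=\infty$. These statements are equivalent to parts 1 and 2.

Finally, for large $C$, with probability close to one three quarters of the squared norm of $\mathbf u$ lie on coordinates with
$$C^{-1}\le(1+(p/p_n^*)^2)\,u(i)^2\le C .$$
This gives part 3. ∎

## Appendix A. Two quoted results

For real $V_1,\dots,V_M$ put $m_V(z)=M^{-1}\sum_i(V_i-z)^{-1}$. Let $m_t(z)$ be the solution of $m_t=m_V(z+tm_t)$ with positive imaginary part, and let $\varrho_t(0)=\pi^{-1}\operatorname{Im}m_t(\mathrm i0)$.

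**Theorem A.1** (Landon, Sosoe and Yau [18, Theorem 2.2]). *Let $\delta>0$. Assume that $\max_i|V_i|\le M^C$ and*
$$M^{\delta-1}\le\eta_1\le M^{-\delta},\qquad\eta_2\le M^{-\delta},\qquad M^\delta\eta_1\le t\le M^{-\delta}\eta_2^2 .$$
*Assume also that $c\le\operatorname{Im}m_V(z)\le C$ for $|\operatorname{Re}z|\le\eta_2$ and $\eta_1\le\operatorname{Im}z\le10$. Let $\mathbf G$ be a GOE matrix, normalized as in Section 2. Consider the eigenvalues of $\operatorname{diag}(V_i)+\sqrt{t/M}\,\mathbf G$, multiplied by $M\varrho_t(0)$. Their correlation functions, tested against smooth compactly supported functions, converge to those of $\mathrm{Sine}_1$.*

**Theorem A.2** (Yurinskii's coupling [19, Chapter 10]). *Let $\mathbf x_i$ be independent centered vectors in $\mathbb R^k$. Let $\eta>0$ and $B=k\eta^{-3}\sum_i\mathbb E\|\mathbf x_i\|^3$. On an enlarged probability space there is a centered Gaussian vector $\mathbf g$ with the covariance of $\sum_i\mathbf x_i$ such that*
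$$\mathbb P\Big(\Big\|\sum_i\mathbf x_i-\mathbf g\Big\|>3\eta\Big)\le CB\,(1+|\log B|/k).$$
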